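# Logarithmically many samples suffice: nonparametric delay tomography and Steel's conjecture without discretization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $O(\log n)$ multicast probes determine an unknown routing tree on $n$ leaves and, to any fixed accuracy and up to translation, the delay distribution of every link. No parametric form or moment assumption is needed, and the order $\log n$ is optimal. The result follows from a general theorem on latent trees: below the Kesten–Stigum threshold, $O(\log n)$ samples suffice for arbitrary trees with arbitrary real edge lengths bounded away from zero. This proves Steel's conjecture without the discretization assumption of earlier proofs. It also covers Gaussian, reversible and general Markov models. All algorithms run in polynomial time.

## 1. Results

Throughout, $T$ is an unknown tree with $n\ge3$ labelled leaves. Its internal vertices have degree at least three. There is no upper bound on degrees or depth.

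### 1.1 Delay tomography

In the multicast model of Lo Presti, Duffield, Horowitz and Towsley [LDHT], one leaf is the source and the edges carry independent random delays $X_e$. Let $D_v$ be the total delay from the source to $v$. Each of $k$ independent probes reveals $D_a$ at all leaves $a$. The goal is to recover $T$ and the laws of the $X_e$. These laws can be identified only up to translation.

Bhamidi, Rajagopal and Roch [BRR] treated bounded delays with variances bounded below. They recovered $T$ from $O(\log^5n)$ probes, and the central moments of order at most $J$ from $\omega(\log^{2J^2+1}n)$ probes. They asked for a better dependence on $J$. To my knowledge these are still the best bounds in $n$. Related work gives consistent estimators on a fixed network [NT], and nonparametric identifiability under conditions on the characteristic functions [CCB].

**Theorem 1.** Let $\mathcal P$ be a weakly compact family of probability laws on $[0,\infty)$ containing no point mass, and let $0<\varepsilon<1$. Suppose that each $X_e$ has, up to an unknown additive constant, an unknown law in $\mathcal P$. There is a polynomial-time algorithm that uses
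$$k\ge C(\mathcal P,\varepsilon)\log(n/\delta)$$
probes and, with probability at least $1-\delta$, outputs $T$ and, for every edge $e$, a law within Lévy distance $\varepsilon$ of a translate of the law of $X_e$.

The hypothesis asks only that the delays be tight and uniformly nonconstant. Tails may be arbitrarily heavy, and characteristic functions may have zeros. When moments exist, we also obtain the optimal dependence on the accuracy.

**Theorem 2.** Let $J\ge2$ and $0<\varepsilon<1$. Suppose $\operatorname{Var}X_e\ge f>0$ and $\mathbb E|X_e-\mathbb EX_e|^{2J}\le M$ for all $e$. Then $C(f,M,J)\,\varepsilon^{-2}\log(n/\delta)$ probes suffice to recover $T$ and all central moments of order at most $J$ within $\varepsilon$, in polynomial time and with probability at least $1-\delta$.

### 1.2 Latent trees and Steel's conjecture

Now let $(\sigma_v)$ be a Markov field on $T$, and observe $k$ independent samples at the leaves. We consider four models, each with its usual edge length $\rho_e$ for $e=uv$.

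- **(C) Circle.** The root state is uniform on the unit circle, and $\sigma_v=\sigma_u\xi_e$ with independent unit complex numbers $\xi_e$ of arbitrary laws. Here $\rho_e=-\log|\mathbb E\xi_e|$.
- **(G) Gaussian.** The field is Gaussian with standard normal marginals, and $\rho_e=-\log|\mathbb E\sigma_u\sigma_v|$.
- **(M) General Markov.** There are $q$ states and an arbitrary transition matrix on each edge. All marginal probabilities are at least $p>0$. The length is the paralinear distance $\rho_e=-\log|\det\Xi_{uv}|$ [La, St1], where
$$\Xi_{uv}(s,t)=\frac{\mathbb P(\sigma_u=s,\sigma_v=t)}{\sqrt{\mathbb P(\sigma_u=s)\,\mathbb P(\sigma_v=t)}}.$$
- **(R) Reversible (GTR).** The field is stationary with transition matrices $e^{\rho_eQ}$. Here $Q$ is an unknown irreducible reversible rate matrix on $q$ states with spectral gap $1$. We are given a lower bound $p>0$ on the stationary probabilities, and $\lambda>1$ such that $Q$ has no eigenvalue in $(-\lambda,-1)$.

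The Cavender–Farris–Neyman (CFN, or Ising), Jukes–Cantor and Potts models belong to (C). To see this, encode states as roots of unity and multiply each sample by an independent uniform phase.

Let $g_*=\frac12\log2$, the Kesten–Stigum threshold. Steel [St2] conjectured that $O(\log n)$ samples suffice for the CFN model when all lengths lie in $[f,g]$ with $0<f\le g<g_*$. The best previous results are as follows.

- Mossel [Mo] proved the conjecture for balanced trees.
- Daskalakis, Mossel and Roch [DMR] proved it for all binary trees, assuming that every length is an integer multiple of a fixed constant. Roch [Ro] extended this to reversible models under the same assumption.
- Without discretization, Mossel, Roch and Sly [MRS] obtained $O(\log^2n)$ for (G) and (R) on balanced trees.

Roch and Sly [RS] write that removing discretization in the logarithmic regime "appears to present significant technical challenges". The preprint of Mihaescu, Hill and Rao [MHR] states a CFN bound without the assumption, but [RS] records that it is needed there too. I know of no earlier logarithmic bound for (M) valid on all trees.

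**Theorem 3.** Let $0<\varepsilon\le f\le g<g_*$. In any of the four models, suppose all edge lengths lie in $[f,g]$, except that one may lie in $[f,2g]$. There is a polynomial-time algorithm that uses
$$k\ge C\varepsilon^{-2}\log(n/\delta)$$
samples and, with probability at least $1-\delta$, outputs $T$ and all edge lengths within $\varepsilon$. The constant $C$ depends only on $g$ in (C) and (G), on $g,q,p$ in (M), and on $g,q,p,\lambda,\varepsilon$ in (R).

The exceptional edge covers rooted trees, after a root of degree two is suppressed. Section 9 shows that the resulting CFN bound $O(f^{-2}\log n)$ is optimal in both $f$ and $n$. It also shows that $g_*$ cannot be increased in the statement for any of the four classes.

Running time counts real arithmetic operations, elementary functions and decompositions of matrices of bounded size. I have not optimized the polynomial. The constant in Theorem 1 comes from compactness and is not explicit.

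### 1.3 The idea

Following [Mo], we alternate between building subtrees and estimating the hidden sequences at their roots. The difficulty is that the data decide which subtrees get built. There are exponentially many possibilities, too many for a union bound. Discretization makes these decisions deterministic. Using fresh samples at each level costs a second logarithm.

We let the decisions remain random. We keep one estimator for each path of $T$ that we discover, and allow estimators to overlap. The estimator kept for a path then depends only on the data beyond its two ends, and it treats the samples symmetrically. This symmetry replaces the union bound over subtrees (Section 4). An order statistic removes the errors caused by overlaps (Section 6).

We also use several known ingredients: recursive linear estimation and three-point bias correction [MP, MRS], tests for short edges [DMR], and Kotlarski's identity [Ko].

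## 2. Signals

For matrices $Y,Z$ with $k$ rows, put $\langle Y,Z\rangle=Y^*Z/k$. Write $Z^i$ for the $i$th row, $\operatorname{avg}$ for the average over $i$, and $|Z|_r=(\operatorname{avg}|Z^i|^r)^{1/r}$. The operator norm is $\|\cdot\|$, and $s_{\min}$ is the least singular value. Let $\rho(u,v)$ be the path metric on $T$. We call (M) and (R) the *finite* models.

**Features.** Define a row vector $\psi_v$ at each vertex. In (C) and (G), let $\psi_v=\sigma_v$. In the finite models, its entries form an orthonormal basis of the mean-zero functions of $\sigma_v$. In (R) we use a common eigenbasis of $Q$, listing the eigenvalue $-1$ first.

Let $d=1$ in (C) and (G), let $d=q-1$ in (M), and let $d$ be the multiplicity of $-1$ in (R). Put $b=d$ in (R) and $b=1$ otherwise. Then
$$\Theta_{uv}:=\mathbb E\,\psi_u^*\psi_v=\operatorname{diag}(P_{uv},\Lambda_{uv}),$$
where $P_{uv}$ is $d\times d$ and the second block can occur only in (R). We have $\|\Theta_{uv}\|\le1$ and $P_{vu}=P_{uv}^*$. Since $\mathbb E[\psi_v\mid\sigma_u]=\psi_u\Theta_{uv}$, the Markov property gives
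$$P_{uw}=P_{uv}P_{vw}\ \ (v\in[u,w]),\qquad|\det P_{uv}|=e^{-b\rho(u,v)},\qquad s_{\min}(P_{uv})\ge e^{-\rho(u,v)}.\tag{1}$$
In (M), the last inequality holds because all singular values are at most one. In (R), for $u\ne v$,
$$\|\Lambda_{uv}\|\le\lambda_0e^{-\rho(u,v)},\qquad\lambda_0:=e^{-(\lambda-1)\varepsilon}<1.\tag{2}$$
Let $S_v$ be the matrix whose rows are the $k$ samples of $\psi_v$.

**Constants.** Put $g_1=(g+g_*)/2$ and $\theta=e^{-g_1}$, so that $2\theta^2>1$. Fix $\kappa\in(0,1/2)$ with
$$2\theta^2>1+\theta^2\kappa^2.\tag{3}$$
After dividing $\varepsilon$ by a constant depending on $g$, assume $\varepsilon\le f/10$ and $4\varepsilon\le g_1-g$.

We use a small tolerance $\eta$ and a large clipping level $\tau$. In Sections 2–6, constants in $O(\cdot)$ depend only on the parameters allowed for $C$ in Theorem 3. They do not depend on $\eta$ or $\tau$, which are chosen as follows.

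- In (C) and (M), $\tau$ is a large constant and $\eta$ is a small constant times $\varepsilon$.
- In (G), $\eta$ is chosen in the same way and $\tau=\infty$.
- In (R), $\eta$ is sufficiently small and $\tau=\eta^{-2}$.

**A preliminary step in (R).** Use a separate batch of $O(\eta^{-2}\log(n/\delta))$ samples to estimate $\Xi_{aa'}$ within $\eta$, by a symmetric matrix, for all distinct leaves $a,a'$. The eigenvalues of $\Xi_{aa'}$ are $1$, then $e^{-\rho(a,a')}$ with multiplicity $d$, and then positive numbers at most $e^{-\lambda\rho(a,a')}$.

Choose the pair with the largest estimated second eigenvalue. Some two leaves share a neighbour, so the chosen pair satisfies $2f\le\rho(a,a')\le3g+O(\eta)$. Its second eigenvalue is therefore separated from the others by a constant. The Weyl and Davis–Kahan perturbation bounds now give $d$, and $d$ functions within $O(\eta)$ of an orthonormal basis of the $-1$ eigenspace of $Q$. We condition on this batch and use that basis for the first $d$ features.

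**Cleaning.** For a $k\times d$ matrix $V$, obtain $\operatorname{cl}(V)$ by shrinking each row of norm greater than $\tau$ to norm $\tau$. In the finite models, then subtract the average row.

Suppose $\langle V,V\rangle\preceq\mathrm{Id}$, and that $V$ has average row zero in the finite models. Then $Z=\operatorname{cl}(V)$ satisfies
$$\langle Z,Z\rangle\preceq\mathrm{Id},\qquad|Z^i|\le2\tau,\qquad|Z|_3\le|V|_3+\sqrt d,\qquad|Z-V|_2^2\le|V|_3^3/\tau.\tag{4}$$
For the last inequality, note that centering is an orthogonal projection fixing $V$.

**Leaf signals.** For a leaf $a$, let $Y_a=S_a$ in (C) and (G). In (M), take as columns of $Y_a$ the indicators of the first $q-1$ states. In (R), take the $d$ estimated eigenfunctions. In both finite models, center these columns. Set
$$Z_a=\operatorname{cl}\big(Y_a\langle Y_a,Y_a\rangle^{-1/2}\big),$$
with $Z_a=0$ if the inverse does not exist.

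**Merging.** Given $Z_1,Z_2$, choose a unitary $W$, as a fixed measurable function of $\langle Z_1,Z_2\rangle$, so that $G=\langle Z_1,Z_2W\rangle$ is positive semidefinite. The polar decomposition provides one, and it is real outside (C). Define
$$V=(Z_1+Z_2W)(2\,\mathrm{Id}+2G)^{-1/2},\qquad Z_1\oplus Z_2=\operatorname{cl}(V).\tag{5}$$
If $\langle Z_j,Z_j\rangle\preceq\mathrm{Id}$ for both inputs, then $\langle V,V\rangle\preceq\mathrm{Id}$. So (4) applies at every merge.

## 3. The algorithm

A *record* is either a leaf or an ordered pair $R=(R_1,R_2)$ of records. The *signal* of a pair is $Z_R=Z_{R_1}\oplus Z_{R_2}$.

**Geometric meaning.** The following notions refer to $T$ and are used only in the analysis. A *segment* is a single leaf or an unoriented path with at least one edge. The *ports* of a path are its interior vertices. For the segment $\{a\}$, the only port and both ends are $a$.

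A leaf $a$ is a *valid* record, with segment $I(a)=\{a\}$. A pair $R=(R_1,R_2)$ is *valid* if:

- $R_1$ and $R_2$ are valid and have disjoint segments;
- the shortest path $[x_1,x_2]$ between these segments joins a port $x_1$ of $I(R_1)$ to a port $x_2$ of $I(R_2)$.

In that case $I(R)=[x_1,x_2]$, and $x_1,x_2$ are the first and second *ends* of $R$.

**Frames.** The algorithm represents each end by a *frame* of six records, grouped in three pairs. Both frames of a leaf consist of six copies of that leaf. The first frame of $R=(R_1,R_2)$ is defined as follows, and the second symmetrically.

- If $R_1$ is a leaf, take six copies of it.
- If $R_1=(R_{11},R_{12})$, take the three pairs $R_{11},R_{12},R_2$, where a leaf $a$ is read as the pair $(a,a)$.

**Distances.** Let $h(Z,Z')=-b^{-1}\log|\det\langle Z,Z'\rangle|$. For a frame with signals $Z_1,\dots,Z_6$, put
$$c_i=\tfrac12\big(h(Z_i,Z_j)+h(Z_i,Z_l)-h(Z_j,Z_l)\big),$$
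where $j,l$ are the first members of the two pairs not containing $i$. The estimated distance between two frames is
$$\hat\rho=\min\Big\{2,\ \text{the 13th largest of the 36 numbers }h(Z_i,Z'_j)-c_i-c'_j\Big\}.\tag{6}$$
If some $c_i$ or $c'_j$ is not a finite number, put $\hat\rho=2$.

**The test.** Given records $R,R'$, let $L$ be the estimated distance between the two frames of $R$, and define $L'$ likewise. Let $\Delta_{ij}$ be the estimated distance from frame $i$ of $R$ to frame $j$ of $R'$. Put
$$\beta=\tfrac12(\Delta_{11}+\Delta_{22}-L-L'),\qquad\alpha_\pm=\tfrac12\big(L\pm(\Delta_{11}-\Delta_{21})\big),\qquad\alpha'_\pm=\tfrac12\big(L'\pm(\Delta_{11}-\Delta_{12})\big).$$
The pair $(R,R')$ *passes* if:

1. all $\Delta_{ij}\le3/2$;
2. $f/2\le\beta\le2g+2\varepsilon$;
3. both $\alpha_\pm$ lie in $[f/2,g+2\varepsilon]$ unless $R$ is a leaf, and likewise for $\alpha'_\pm$ and $R'$.

**Algorithm.** Begin by storing the leaves. In each round, examine the ordered pairs of records stored before that round, in lexicographic order of their expressions. Store a pair if it passes and no stored record has the same unordered pair of ends. Two ends are declared equal when their estimated distance is less than $f/2$.

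Stop when a round adds nothing. Output a minimum spanning tree on the distinct ends, with weights $\hat\rho$.

Give up if more than $4n^2$ records are stored or a stored record repeats a leaf. This makes the running time polynomial on every input.

## 4. Why the samples can be reused

We analyse an *ideal process* that knows $T$. It follows the same rounds and stores a pair exactly when the pair is valid, passes the test, and has a segment not yet stored. This process is defined for all data, and its choices depend on the data. Section 6 shows that, with high probability, the algorithm coincides with it.

For a segment $I$, let $Z_I$ be the signal that the ideal process stores for $I$, or zero if it stores none.

A *position* is a pair $(I,x)$ with $x$ a port of $I$. Its *territory* $U(I,x)$ consists of $x$ and the components of $T-x$ that meet $I$. Thus a leaf position has a one-vertex territory. Every territory is connected and is attached to the rest of $T$ only through its port. Since $T$ has fewer than $2n$ vertices, there are $O(n^3)$ positions.

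Let $\Gamma$ be the following group of $k\times k$ matrices, acting on the samples:

- in the finite models, the permutation matrices;
- in (C), products of permutation matrices and diagonal unitary matrices;
- in (G), all orthogonal matrices.

**Lemma 4.** For every position $(I,x)$, the signal $Z_I$ is a function of the leaf data in $U(I,x)$. Applying $\gamma\in\Gamma$ to these data replaces $Z_I$ by $\gamma Z_I$.

*Proof.* For a path $I$, let $\operatorname{Out}(I)$ be the set of vertices whose nearest point in $I$ is an end of $I$. Put $\operatorname{Out}(\{a\})=\{a\}$. Then $\operatorname{Out}(I)\subseteq U(I,x)$ for every port $x$. If a valid pair with segments $I_1,I_2$ has segment $I=[x_1,x_2]$, then
$$\operatorname{Out}(I_j)\subseteq U(I_j,x_j)\subseteq\operatorname{Out}(I).\tag{7}$$

We claim that the record stored for $I$ by the end of round $t$, or its absence, is determined by the leaf data in $\operatorname{Out}(I)$. Use induction on $t$. By (7), those data determine all valid pairs with segment $I$ available in round $t$. They also determine which of these pairs pass, since a test uses only the leaves of the tested records. If $I$ is not yet stored, the lexicographically first passing pair is chosen. This proves the claim.

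Forming leaf signals, cleaning and merging all commute with $\Gamma$. Every decision depends on the data only through inner products of signals, and $\Gamma$ preserves these. This proves the second assertion. ∎

For a position $(I,x)$, write $K=\langle S_x,Z_I\rangle$. This is a random matrix, and we never compare it with a population value.

**Lemma 5.** The following hold simultaneously, except with probability $O(n^6)e^{-c\eta^2k}$. The constant $c>0$ may also depend on $\tau$.

(a) For all vertices $u,v$, we have $\|\langle S_u,S_v\rangle-\Theta_{uv}\|\le\eta$. In the finite models, each $S_v$ has average row of norm at most $\eta$, and every state has empirical frequency at least $p/2$ at every vertex.

(b) For every position $(I,x)$ and every $y\notin U(I,x)$,
$$\langle S_y,Z_I\rangle=\Theta_{yx}K+O(\eta).$$

(c) For positions $(I,x)$ and $(I',x')$ with disjoint territories,
$$\langle Z_{I'},Z_I\rangle=K'^*\,\Theta_{x'x}K+O(\eta).$$

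(d) For the same pairs, in every model except (G), $\operatorname{avg}|Z_I^i|^2|Z_{I'}^i|=O(1)$.

*Proof.* Part (a) follows from Hoeffding's inequality, or from Bernstein's inequality in (G).

Fix $(I,x)$, and write $U=U(I,x)$ and $Z=Z_I$. Condition on all samples at $x$ and outside $U$. Let $\Gamma_x\le\Gamma$ be the stabilizer of the state sequence at $x$. The conditional law of the data in $U$ is invariant under $\Gamma_x$, for the following reasons.

- In the finite models, $\Gamma_x$ permutes samples having the same state at $x$. These samples are conditionally i.i.d.
- In (C), divide each sample by its state at $x$. The resulting samples in $U$ are i.i.d. and independent of the conditioning, and $\Gamma_x$ permutes them.
- In (G), each column of data in $U$ is a multiple of $S_x$ plus noise. The noise matrix has i.i.d. centered Gaussian rows and is independent of the conditioning.

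By Lemma 4, $Z$ therefore has the same conditional law as $\gamma Z$, where $\gamma$ is drawn uniformly from $\Gamma_x$, conditionally independently of $Z$. The average of $\gamma Z$ over $\gamma$ is $\Pi Z$. Here $\Pi$ is the orthogonal projection onto the span of $S_x$ in (C) and (G), and onto all functions of the state at $x$ in the finite models.

Let $Y$ be $S_y$ as in (b), or $Z_{I'}$ as in (c). The conditioning fixes $Y$; in the second case this follows from Lemma 4. We claim that
$$\langle Y,Z-\Pi Z\rangle=O(\eta)\tag{8}$$
except with probability $O(e^{-c\eta^2k})$. It suffices to fix $Z$ and use only the randomness of $\gamma$.

In (G), the vector $\gamma(Z-\Pi Z)$ is uniform on a sphere of radius at most $\sqrt k$ in a space of dimension $k-1$. Also $|Y|_2=O(1)$, by (a) or (4). Concentration on the sphere gives (8).

In the other models, $\Gamma_x$ is isomorphic to a product of symmetric groups on $k$ points in total. A transposition changes each entry of $\langle Y,\gamma Z\rangle$ by $O(\tau^2/k)$. Expose the permutation one value at a time and apply Azuma's inequality, as in [Ma]. This gives (8).

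By (a), the columns of $S_x$, together with the constant column in the finite models, form a basis of the range of $\Pi$ with Gram matrix $\mathrm{Id}+O(\eta)$. In the finite models $Z$ is centered. Hence $|\Pi Z-S_xK|_2=O(\eta)$, and (8) gives
$$\langle Y,Z\rangle=\langle Y,S_x\rangle K+O(\eta).$$
With $Y=S_y$ this proves (b). With $Y=Z_{I'}$, apply (b) to $(I',x')$ to obtain (c).

For (d), the same permutation argument shows that the average is within $1$ of its mean over $\gamma$. Recall that $|Z|_2^2$ and $|Z_{I'}|_2^2$ are at most $d$. In (C), that mean is therefore at most $d^{3/2}$. In the finite models, the average of $|Z^i|^2$ over the samples with any given state at $x$ is at most $2d/p$, so the mean is at most $2d^{3/2}/p$.

A union bound over pairs of positions finishes the proof. ∎

For $k$ as in Theorem 3, these conclusions hold with the required probability. We assume them in Sections 5 and 6, which are deterministic.

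## 5. The signals do not degrade

Let $A$ consist of the first $d$ rows of $K$, and let $B$ consist of the remaining rows, which exist only in (R). Put $s=\min\{1,s_{\min}(A)\}$. Call the position *good* if
$$s\ge\kappa\qquad\text{and}\qquad\|B\|\le\sqrt\eta\,s.$$

**Lemma 6.** Leaf positions are good. Suppose the ideal process stores $(R_1,R_2)$ for $I=[x_1,x_2]$, and both positions $(I(R_j),x_j)$ are good. Then $(I,x)$ is good for every port $x$ within distance $g_1$ of both $x_1$ and $x_2$.

*Proof.* **Leaves.** By Lemma 5(a), $\langle Y_a,Y_a\rangle$ is invertible. Outside (G), the normalized rows have norm $O(1)$. So cleaning does nothing when $\tau$ is large, and $\langle Z_a,Z_a\rangle=\mathrm{Id}$.

In (C), (G) and (R), $Z_a$ is within $O(\eta)$ in $|\cdot|_2$ of the first $d$ columns of $S_a$. In (M), its columns span the centered functions of the state, so $|S_a-Z_aA^*|_2=O(\eta)$. In all cases,
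$$AA^*=\mathrm{Id}+O(\eta),\qquad B=O(\eta).\tag{9}$$
Thus leaf positions are good.

**The cost of cleaning.** Outside (G), consider any merge stored by the ideal process. Its two inputs have disjoint territories, and $|V^i|\le(|Z_1^i|+|Z_2^i|)/\sqrt2$. Let $m=\max_j|Z_j|_3$. Expanding the cube and using Lemma 5(d),
$$|V|_3\le2^{-1/2}\big(2m^3+O(1)\big)^{1/3}\le2^{-1/6}m+O(1).$$
By (4) and induction, $|V|_3=O(1)$ at every stored merge, uniformly in $\tau$. Hence $|\operatorname{cl}(V)-V|_2=O(\tau^{-1/2})$. In (G) this difference is zero. Put $\zeta=\eta+\tau^{-1/2}$.

**The recursion.** Let $A_j,B_j,s_j$ belong to the two inputs. Absorb the unitary $W$ into $Z_2$, which changes neither $s_2$ nor $\|B_2\|$. Put
$$M_j=P_{xx_j}A_j,\qquad r_j=e^{-\rho(x,x_j)}s_j\in[\theta\kappa,1],\qquad H=2\,\mathrm{Id}+2G.$$
By (1), $s_{\min}(M_j)\ge r_j$. Since $\|B_1\|\|B_2\|\le\eta$, Lemma 5(c) gives
$$G=M_1^*M_2+O(\eta).$$
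As $G$ is positive semidefinite, all its eigenvalues are at least $r_1r_2-O(\eta)$.

The vertex $x$ lies outside both input territories, so Lemma 5(b) gives
$$A=(M_1+M_2)H^{-1/2}+O(\zeta),\qquad B=(\Lambda_{xx_1}B_1+\Lambda_{xx_2}B_2)H^{-1/2}+O(\zeta).$$
It follows that
$$A^*A\succeq H^{-1/2}\big((r_1^2+r_2^2)\mathrm{Id}+2G\big)H^{-1/2}-O(\zeta)\,\mathrm{Id}.$$
The function $t\mapsto(r_1^2+r_2^2+2t)/(2+2t)$ is nondecreasing and Lipschitz for $t\ge0$. Evaluating it at $r_1r_2$ yields
$$s\ge F-O(\zeta),\qquad F:=\frac{r_1+r_2}{\sqrt{2+2r_1r_2}}\le1.\tag{10}$$
The derivative of $F$ in $r_1$ has the sign of $2+r_1r_2-r_2^2>0$, and symmetrically for $r_2$. By (3),
$$F\ge\frac{\sqrt2\,\theta\kappa}{\sqrt{1+\theta^2\kappa^2}}>\kappa.$$
So $s\ge\kappa$ once $\zeta$ is below a fixed constant.

In (R) we have $\zeta=2\eta$. By (2), $\|\Lambda_{xx_j}B_j\|\le\lambda_0\sqrt\eta\,r_j$. Also $\|H^{-1/2}\|\le(2+2r_1r_2)^{-1/2}+O(\eta)$. Therefore
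$$\|B\|\le\lambda_0\sqrt\eta\,F+O(\eta).$$
Since $\lambda_0<1$ and $F\ge\kappa$, (10) shows that this is at most $\sqrt\eta\,s$ for small $\eta$. ∎

## 6. Proof of Theorem 3

Call every leaf *short*. Call a valid record $(R_1,R_2)$ with ends $x_1,x_2$ *short* if:

- $R_1$ and $R_2$ are short and are stored by the ideal process;
- $\rho(x_1,x_2)\le2g_1$;
- each $x_j$ is within $g_1$ of both ends of $I(R_j)$.

By Lemma 6 and induction, the two positions $(I(R_j),x_j)$ of a short pair are good.

**Lemma 7.** Let $x,y$ be ends of short records. The estimated distance between their frames is within $\varepsilon$ of $\min\{2,\rho(x,y)\}$.

*Proof.* The six signals in the frame of $x$ belong to good positions. Denote their ports by $u_i$ and their territories by $U_i$. Then $\rho(x,u_i)\le3g_1$.

If $x$ is a leaf, all $U_i$ equal $\{x\}$. Otherwise, say $x$ is the first end of $(R_1,R_2)$. The segment $I(R_1)$ leaves $x$ in two directions, and the path to $I(R_2)$ leaves in a third. Hence the three pairs of territories lie in three different components of $T-x$. Within each pair, the territories are disjoint or are the same leaf. Define $v_j,V_j$ similarly for $y$.

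Call two positions *separated* if their territories are disjoint or are the same leaf. For a good position, put $\ell=-b^{-1}\log|\det A|=O(1)$. For separated good positions with ports $u,u'$,
$$|\det\langle Z,Z'\rangle|=e^{-b(\rho(u,u')+\ell+\ell')}+O(\eta).\tag{11}$$
For disjoint territories this follows from Lemma 5(c), (1) and $\|B\|\|B'\|\le\eta$. For a repeated leaf it follows from (9).

Within one frame, the main term of (11) is bounded below by a positive constant. Taking logarithms gives
$$c_i=\rho(x,u_i)+\ell_i+O(\eta).$$

Put $m_{ij}=|\det\langle Z_i,Z'_j\rangle|\,e^{b(c_i+c'_j)}$. If the pair $(i,j)$ is separated, then
$$m_{ij}=e^{-b(\rho(u_i,v_j)-\rho(u_i,x)-\rho(y,v_j))}+O(\eta)\ \ge\ e^{-b\rho(x,y)}-O(\eta),\tag{12}$$
by the triangle inequality.

*At most 12 pairs are not separated.* If two territories meet, one contains the port of the other. This holds because each is connected and is attached to its complement only through its port. If the containing territory is a single leaf, both positions are that leaf, and they are separated. The nonleaf territories of one frame are pairwise disjoint. So each of the twelve ports lies in at most one nonleaf territory of the other frame, which gives the bound.

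*At least 16 pairs attain equality in (12), up to $O(\eta)$.* Suppose $x\ne y$. At least four $U_i$ avoid the component of $T-x$ containing $y$. At least four $V_j$ avoid the component of $T-y$ containing $x$. These sixteen pairs are separated, and their paths $[u_i,v_j]$ pass through $x$ and then $y$. If $x=y$ is internal, at least 24 pairs lie in different components of $T-x$, and these attain equality. If $x=y$ is a leaf, all 36 do.

The 13th smallest $m_{ij}$ is therefore $e^{-b\rho(x,y)}+O(\eta)$. The map $m\mapsto\min\{2,-b^{-1}\log m\}$ is Lipschitz on $[0,\infty)$. So the error in (6) is $O(\eta)$, which is at most $\varepsilon$ by our choice of $\eta$. ∎

**The test is sound.** Let $R,R'$ be short records stored by the ideal process. First evaluate the formulas of the test with exact distances.

- If the two segments meet, the triangle inequality through a common vertex gives $\beta\le0$.
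- If they are disjoint and joined by the shortest path $[x,y]$, then $\beta=\rho(x,y)$. The numbers $\alpha_\pm$ are the distances from $x$ to the ends of $I(R)$, and similarly for $\alpha'_\pm$ and $y$.

Now suppose the pair passes. By condition 1 and Lemma 7, all six true distances involved are below $2$. Hence $\beta,\alpha_\pm,\alpha'_\pm$ are within $2\varepsilon$ of their exact values. Condition 2 forces the segments to be disjoint and at distance at most $2g_1$. Condition 3 forces $x$ and $y$ to be ports, each within $g+4\varepsilon\le g_1$ of the ends of its segment. So $(R,R')$ is valid and short.

**The algorithm equals the ideal process.** Suppose they agree up to some step and all records stored so far are short. A passing pair is then valid and short. By Lemma 7, its ends are compared correctly with all stored ends, since distinct vertices are at distance at least $f$. The two processes therefore make the same decision. By induction they agree throughout. The algorithm never gives up, because there are fewer than $4n^2$ segments and valid records do not repeat leaves.

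**Every vertex is found.** Root $T$ at an edge, choosing the exceptional edge if there is one. We claim that $[y,y']$ is stored whenever $y,y'$ are distinct children of one vertex.

Use induction on height. For $y$, take its leaf record if it is a leaf. Otherwise take the stored record for the segment joining two of its children. Do the same for $y'$. These two records form a valid pair with segment $[y,y']$. With exact distances, $\beta\in[f,2g]$, the relevant $\alpha_\pm,\alpha'_\pm$ lie in $[f,g]$, and $\Delta_{ij}\le4g<1.39$. Since $\varepsilon<0.04$, the pair passes. So some record for $[y,y']$ is stored.

The same argument stores the root edge. Hence every vertex of $T$ is an end of a stored record.

**The output is correct.** Let $u,v$ be distinct and nonadjacent, and let $e$ lie on $[u,v]$. Then $\min\{2,\rho(u,v)\}\ge\rho_e+f$. By Lemma 7, the estimated weight of $uv$ exceeds that of every edge on $[u,v]$. So $T$ is the unique minimum spanning tree, and its weights are correct within $\varepsilon$. ∎

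We will use one further consequence. If there is no exceptional edge, the root edge above is arbitrary. Together with Lemma 6, this gives:

$(\ast)$ *For every two-edge path $y,x,y'$, the segment $[y,y']$ is stored and the position $([y,y'],x)$ is good.*

## 7. Proof of Theorem 1

Write $\varphi_\mu$ for the characteristic function of $\mu$. It is jointly continuous in the law and the argument.

### Step 1: the topology

By tightness, choose $L$ with $\mu([-L,L])\ge1-\varepsilon/3$ for all $\mu\in\mathcal P$. There is $0<\omega_0\le1/L$ such that, for all $\mu\in\mathcal P$ and $0<\omega\le\omega_0$,
$$|\varphi_\mu(\omega)-1|\le1/10\qquad\text{and}\qquad|\varphi_\mu(\omega)|<1.\tag{13}$$
The first inequality follows from tightness. If the second failed at frequencies tending to zero, there would be laws in $\mathcal P$ supported on translated lattices with spacings tending to infinity. By tightness, a subsequence would converge to a point mass, which is excluded.

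From now on $\omega\in[\omega_0/2,\omega_0]$. By compactness, $-\log|\varphi_\mu(\omega)|\in[f,\log(10/9)]$ for a fixed $f>0$. Put $\sigma_v=e^{i\omega D_v}$, multiplied by an independent uniform phase for each probe. This is model (C), and $\log(10/9)<g_*$. So Theorem 3 recovers $T$.

This step does not use nonnegativity of the delays.

### Step 2: finitely many frequencies determine the law

Define the translation-invariant quantities
$$\chi_{\mu,\omega}(m)=\varphi_\mu(m\omega)\left(\frac{|\varphi_\mu(\omega)|}{\varphi_\mu(\omega)}\right)^m.$$

**Lemma 8.** There are $N$ and $\zeta_0>0$ such that the following holds for all $\mu,\nu\in\mathcal P$ and all $\omega$. If $|\chi_{\mu,\omega}(m)-\chi_{\nu,\omega}(m)|\le\zeta_0$ for $1\le m\le N$, then $\nu$ is within Lévy distance $\varepsilon$ of a translate of $\mu$.

*Proof.* Otherwise compactness gives $\mu,\nu,\omega$ with $\chi_{\mu,\omega}(m)=\chi_{\nu,\omega}(m)$ for every $m$, and with $\nu$ at distance at least $\varepsilon$ from every translate of $\mu$.

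Translate each law by $-\arg\varphi(\omega)/\omega$, using its own characteristic function. By (13), the shifts have size at most $1/\omega$. The translated laws have equal Fourier coefficients at all multiples of $\omega$, so they agree modulo $2\pi/\omega$. Each gives mass at least $1-\varepsilon/3$ to $(-\pi/\omega,\pi/\omega]$. Their total variation distance, and hence their Lévy distance, is at most $2\varepsilon/3$. This is a contradiction. ∎

Increase $N$ to a power of two, and put $r=4N(1+\log_2N)+1$.

**Lemma 9.** There are a finite set $\mathcal F\subset[\omega_0/2,\omega_0]$ and $c_0\in(0,1)$ with the following property. For any $\mu_1,\dots,\mu_r\in\mathcal P$, some $\omega\in\mathcal F$ satisfies $|\varphi_{\mu_j}(m\omega)|\ge c_0$ for all $j$ and all $|m|\le N$.

*Proof.* Since $\mu$ is supported on $[0,\infty)$, $\varphi_\mu$ extends continuously to the closed upper half-plane and is holomorphic inside. If it vanished on a real interval, Schwarz reflection would force it to vanish identically. Its real zero set is therefore nowhere dense.

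So for each tuple, some $\omega$ makes all the required values nonzero. For fixed $\omega$, this is an open condition on the compact space $\mathcal P^r$. Take a finite subcover, indexed by $\mathcal F$. The function $\max_{\omega\in\mathcal F}\min_{j,m}|\varphi_{\mu_j}(m\omega)|$ is continuous and positive, so it is bounded below. ∎

### Step 3: reaching high frequencies

At frequency $m\omega$, the model may be far above the Kesten–Stigum threshold. We reach this frequency by multiplying $m$ signals of frequency $\omega$.

Run the algorithm for every $\omega\in\mathcal F$. In the analysis we use the ideal signals, which equal the computed ones with high probability.

Fix an edge $e=uv$, oriented away from the source. We construct four *arms*, each a list of $N$ positions. Arms 1 and 2 start at $u$, and arms 3 and 4 start at $v$. All choices are made by a fixed rule from $T$.

If an endpoint is a leaf, both of its arms consist of $N$ copies of that leaf. Otherwise, start its two arms at two different neighbours off $e$. In each arm, repeat the following $\log_2N$ times: replace every internal vertex by two neighbours farther from $e$, and replace every leaf by two copies of itself. At each resulting internal vertex, take the position formed by two neighbours still farther from $e$. At each leaf, take the leaf position.

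These positions are good by $(\ast)$. Their territories are disjoint, apart from repeated leaves. The paths joining their ports to $e$ use no edge inside a territory, and different arms use disjoint sets of edges. Including $e$, these paths have at most $r$ edges.

All products of vectors below are entrywise. Let $F^{(t)}_m$ be the product of the first $m$ signals of arm $t$. Put
$$H_m=\overline{F^{(1)}_m}\,F^{(3)}_m\quad(1\le m\le N),\qquad H'_1=\overline{F^{(2)}_1}\,F^{(4)}_1,\qquad H'_{-1}=\overline{H'_1}.$$

Write the signal at a port $w$ as $S_wE_w$. By Lemma 4, $E_w$ is a permutation-equivariant function of the increments inside that territory. The vectors $E_w$ are therefore bounded, exchangeable, mutually independent, and independent of the increments on the joining paths. At a leaf, $E_w$ is identically one. Goodness gives $\kappa\le|\operatorname{avg}E_w|\le1$.

Thus $H_m$ is a product of three kinds of factor:

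- the vector $\xi_e^m$;
- a monomial in the path increments of arms 1 and 3, with exponents of absolute value at most $m$;
- $2m$ factors $E_w$ or $\overline{E_w}$.

Let $a_m$ be the expectation of the monomial times the product of the empirical averages of these last $2m$ factors. Define $a'_l$ in the same way from $H'_l$, for $l=\pm1$. Let $\varphi$ be the characteristic function of $X_e$.

Fix $\eta'>0$. Except with probability $Ce^{-ck}$, where $C,c$ depend only on $\mathcal P,\varepsilon,\eta'$, the following hold within $\eta'$:
$$\operatorname{avg}H_m\approx\varphi(m\omega)a_m,\qquad\operatorname{avg}H'_l\approx\varphi(l\omega)a'_l,\qquad\operatorname{avg}(H_mH'_l)\approx\varphi((m+l)\omega)\,a_ma'_l.\tag{14}$$
To see this, let $E$ be a bounded exchangeable vector independent of a bounded vector $Y$. The permutation argument of Lemma 5 shows that $\operatorname{avg}(EY)$ is close to $\operatorname{avg}E\cdot\operatorname{avg}Y$, with exponentially small failure probability. Remove the factors $E_w$ one at a time in this way. What remains has i.i.d. entries, so Hoeffding's inequality applies, and its expectation factors over the edges.

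Take a union bound over all $e,m,l$ and $\omega\in\mathcal F$.

### Step 4: recovering each law

For each edge, choose $\omega\in\mathcal F$ to maximize the least of
$$|\operatorname{avg}H_1|,\ \dots,\ |\operatorname{avg}H_N|,\ |\operatorname{avg}H'_1|.$$
By Lemma 9 and (14), this maximum is at least $c_0^r\kappa^{2N}-\eta'$. For small $\eta'$ we may therefore divide in (14), and the unknown factors cancel:
$$\frac{\operatorname{avg}(H_mH'_l)}{\operatorname{avg}H_m\cdot\operatorname{avg}H'_l}=\Phi(m,l)+O(\eta'),\qquad\Phi(m,l):=\frac{\varphi((m+l)\omega)}{\varphi(m\omega)\varphi(l\omega)}=O(1).$$
Here the implied constants depend only on $\mathcal P$ and $\varepsilon$. The sequence $\chi$ of $X_e$ satisfies
$$\chi(1)=|\Phi(1,-1)|^{-1/2},\qquad\chi(m+1)=\Phi(m,1)\,\chi(m)\,\chi(1).$$
So, for $\eta'$ small enough, we obtain $\chi(1),\dots,\chi(N)$ within $\zeta_0/4$.

By compactness, a fixed finite subset of $\mathcal P$ approximates these $N$ values within $\zeta_0/4$, for every law in $\mathcal P$ and every $\omega\in\mathcal F$. Output the member of this subset closest to the estimates in the maximum norm. Its values are within $3\zeta_0/4$ of the true ones, and Lemma 8 finishes the proof. ∎

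## 8. Proof of Theorem 2

The centered laws satisfying the hypotheses form a weakly compact family on $\mathbb R$ with no point mass. So Step 1 of Section 7 recovers $T$.

Fix $e=uv$, oriented away from the source. At each internal endpoint, choose two neighbours off $e$. From each chosen neighbour, walk away from $e$, choosing uniformly at every branching until a leaf is reached. Average the leaf delays under the exit law of this walk. At a leaf endpoint, use its observed delay twice. This gives observable variables $\bar D_1,\bar D_2$ at $u$ and $\bar D_3,\bar D_4$ at $v$.

Each $\bar D_t$ differs from the delay at its endpoint by $\sum_{e'}\pm a_{e'}X_{e'}$, where $a_{e'}$ is the probability that the route from the endpoint uses $e'$. At depth $j\ge0$, these probabilities sum to at most one and are each at most $2^{-j}$. Hence $\sum a_{e'}^2\le2$.

Now put
$$Y=\bar D_3-\bar D_1=X_e+E,\qquad Y'=\bar D_4-\bar D_2=X_e+E'.$$
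The variables $X_e,E,E'$ involve disjoint sets of edges and are independent. By the Marcinkiewicz–Zygmund and Minkowski inequalities, $Y$ and $Y'$ have central moments of order $2J$ bounded in terms of $M$ and $J$.

For $2\le j\le J$, the joint cumulant of $j-1$ copies of $Y$ and one copy of $Y'$ equals the $j$th cumulant of $X_e$. This follows from multilinearity and independence. (Joint cumulants are used to isolate shared links in [SJSB].)

Use one batch of $O(\log(n/\delta))$ probes to compute sample medians of $Y$ and $Y'$ for every edge. By the Chebyshev and Hoeffding inequalities, all are within $O(1)$ of the corresponding means, except with probability $\delta/3$. Subtract these medians. Every monomial of degree at most $J$ in the shifted variables now has bounded second moment.

Split the remaining probes into $O(\log(n/\delta))$ blocks of size $O(\varepsilon^{-2})$. Estimate each mixed moment by the median of its block averages. The same two inequalities show that all errors are at most $c\varepsilon$, for any prescribed constant $c>0$, except with probability $\delta/3$.

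Joint cumulants are fixed polynomials in these bounded moments, and those of order at least two are unchanged by shifts. The central moments of $X_e$ are fixed polynomials in its cumulants of orders $2,\dots,J$. Taking $c$ small proves the theorem. ∎

## 9. Optimality

For $n\ge7$, consider a tree with $m=\lfloor(n-1)/3\rfloor$ disjoint pendant subtrees of shape $((a,b),c)$, none containing the source. Call the edge above the pair $(a,b)$ the *inner edge* of the triple.

**The factor $\log n$ in tomography.** Give every edge a fair $\{0,1\}$ delay, and choose independently and uniformly among the three resolutions of each triple. With probability $2^{-k}$, an inner edge has delay zero in every probe. The data then do not depend on that triple's resolution. Even if all edge delays are revealed, every estimator succeeds with probability at most
$$\left(1-\tfrac23\,2^{-k}\right)^m.$$
So constant success probability requires $k\ge\log_2n-O(1)$.

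**The factor $f^{-2}\log n$ for CFN.** Fix $g$. Give the inner edges length $f$ and all other edges length $g$. Consider the $m$ alternatives that each change the resolution of one triple. Conditionally on the top vertex of that triple, its eight leaf patterns have probabilities bounded below, and these probabilities change by $O(f)$. The Kullback–Leibler divergence from the original model is therefore $O(f^2)$ per sample. Fano's inequality gives $k=\Omega(f^{-2}\log n)$.

**The factor $\varepsilon^{-2}\log n$ for moments.** Take a star with Bernoulli$(1/4)$ delays, and raise the parameter on one unknown receiver edge by $5\varepsilon$. For small $\varepsilon$, estimating all variances within $\varepsilon$ identifies that edge. Each alternative has divergence $O(\varepsilon^2)$ per probe. Fano's inequality gives $k=\Omega(\varepsilon^{-2}\log n)$.

**The threshold.** For $g>g_*$, polynomially many samples are necessary in the CFN model [Mo] and in the Gaussian model [MRS]. The CFN model belongs to (C), and to (R) with $q=2$. It also embeds in (M) for every $q$, with unchanged edge lengths, by adding $q-2$ states that never mutate. So $g_*$ is the best threshold valid for each class as a whole. We make no claim about whether a particular rate matrix with $q>2$ allows a larger one.
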